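\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\NMix}{NMix}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Tw}{Tw}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
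\newcommand{\bbA}{\mathbb A}\newcommand{\bbG}{\mathbb G}\newcommand{\bbK}{\mathbb K}
\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbZ}{\mathbb Z}

\title[NC mixed motives beyond their Hopf dg algebra]{Noncommutative mixed motives\\ beyond their motivic Hopf dg algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, over any field, Kontsevich's category of noncommutative (=NC) mixed motives with rational coefficients is a non-trivial one-parameter deformation. Inverting the parameter $\tau$ yields the localizing variant of the category, and reduction modulo $\tau$ is the weight complex functor. The motivic Hopf dg algebra of Hochschild homology depends only on the generic fiber. Hence the NC analogues of the conservativity conjecture and of Tannakian reconstruction are false. We also obtain a non-zero NC mixed motive orthogonal to all smooth projective schemes, a copy of $\bbZ^2$ in the Picard group, and, unless the field is algebraic over a finite field, uncountably many points of the Balmer spectrum. The parameter comes from gluing two categories attached to surfaces, with coefficients in a dg category whose double shift is a product of commutators.
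\end{abstract}
\maketitle

\section{Introduction}
\subsection*{Noncommutative mixed motives}
Fix a field $k$ and a non-zero commutative $\bbQ$-algebra $R$. Kontsevich's category $\NMix(k;R)$ is the thick subcategory of additive motives generated by the objects $U(\cA)$, with $\cA$ a smooth proper dg category; see \cite{CT} and \cite[\S4]{Hopf}. Its mapping spectra are given by connective $K$-theory. The direct summands of the generators form the category $\NChow(k)_R$ of NC Chow motives. They are the heart of a weight structure \cite{Weight}, so there is a symmetric monoidal weight complex functor \cite{Aoki,Bondarko}
$$t:\NMix(k;R)\longrightarrow K^b(\NChow(k)_R).$$
Working with localizing motives, hence with nonconnective $K$-theory, one gets a variant $\NMix_L(k;R)$ and a symmetric monoidal functor
$$L:\NMix(k;R)\longrightarrow \NMix_L(k;R).$$
Since regular schemes have no negative $K$-theory, $L$ is fully faithful on the thick subcategory generated by the smooth projective schemes.

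\subsection*{Motivic Hopf dg algebras}
Suppose that $k$ has characteristic zero and that $R$ is a $k$-algebra. In \cite{Hopf}, Tabuada applied Ayoub's weak Tannakian formalism \cite{Ayoub} to Hochschild homology $HH^k_R:\NMix(k;R)^\oplus\to\cD(R)$, where $\oplus$ denotes closure under direct sums. This produces a Hopf dg algebra $\cH(\NMix(k;R)^\oplus)$ and a lift of $HH^k_R$ to its comodules. For Voevodsky's motives, the realizations are expected to be conservative on compact objects, and the Hopf algebra is expected to recover the category. This leads to three questions:
\begin{itemize}
\item[(a)] Does $\cH(\NMix(k;R)^\oplus)$ recover $\NMix(k;R)$? Is $HH^k_R$ at least conservative?
\item[(b)] How is $\NMix(k;R)$ related to $\NMix_L(k;R)$?
\item[(c)] Is $\NMix(k;R)$ generated by the smooth projective schemes?
\end{itemize}
We answer (b) by a structure theorem, and deduce negative answers to (a) and (c).

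\section{Statement of results}
\subsection*{The deformation}
We write $\one:=U(k)$.

\begin{theorem}\label{thm:def}
There exist a $\otimes$-invertible object $T\in\NChow(k)_R$ with $L(T)\simeq\one[1]$, and a morphism $\tau:T^{-1}[1]\to\one$ in $\NMix(k;R)$, whose cone $C\tau$ is non-zero and has the following properties.
\begin{itemize}
\item[(i)] The functor $L:\NMix(k;R)^\oplus\to\NMix_L(k;R)^\oplus$ is the smashing localization which inverts $\tau$. In particular, $\NMix_L(k;R)$ is the idempotent completion of the quotient of $\NMix(k;R)$ by the thick $\otimes$-ideal generated by $C\tau$.
\item[(ii)] The object $C\tau$ is a commutative algebra. Its category of compact modules is $K^b(\NChow(k)_R)$, and $t$ identifies with $-\otimes C\tau$.
\end{itemize}
\end{theorem}

So $\NMix(k;R)$ is a family with generic fiber $\NMix_L(k;R)$ and special fiber $K^b(\NChow(k)_R)$. This is the pattern of Pstr\k{a}gowski's synthetic spectra \cite{Pst}, from which we borrow the notation.

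\subsection*{Motivic Hopf dg algebras}
\begin{theorem}\label{thm:hopf}
Let $k$ be of characteristic zero and $R$ a $k$-algebra.
\begin{itemize}
\item[(i)] The functor $L$ induces an isomorphism of Hopf dg algebras
$$\cH(\NMix(k;R)^\oplus)\simeq\cH(\NMix_L(k;R)^\oplus).$$
\item[(ii)] The functor $HH^k_R$ is not conservative on $\NMix(k;R)$. Its lift to comodules is neither faithful nor conservative.
\end{itemize}
\end{theorem}

Replacing Hochschild homology by another realization of localizing motives does not help, since $L(C\tau)=0$.

\subsection*{Motives which do not come from schemes}
\begin{theorem}\label{thm:exotic}
Let $k$ be any field.
\begin{itemize}
\item[(i)] The non-zero object $\Phi:=C\tau\otimes T[-1]$ satisfies $\Hom(U(\perf X)[n],\Phi)=0$ for every smooth projective $k$-scheme $X$ and every $n\in\bbZ$. In particular, these schemes do not generate $\NMix(k;R)^\oplus$.
\item[(ii)] The map $\bbZ^2\to\mathrm{Pic}(\NMix(k;R))$, $(a,b)\mapsto T^{\otimes a}[b]$, is injective.
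\end{itemize}
\end{theorem}

For comparison, Bondarko and Tabuada \cite{BT} proved that the subcategory generated by the central simple algebras has Picard group $\mathrm{Br}(k)\times\bbZ$ (with integral coefficients).

The Balmer spectrum of Voevodsky's rational geometric motives is expected to be a point. The NC spectrum is much larger. Let $k^\times_\bbQ:=k^\times\otimes\bbQ$.

\begin{theorem}\label{thm:spc}
The set of $\bbQ$-subspaces of $k^\times_\bbQ$ injects into the set of prime thick $\otimes$-ideals of $\NMix(k;\bbQ)$. The latter is therefore uncountable, unless $k$ is algebraic over a finite field.
\end{theorem}

\subsection*{Kummer motives}
All these results rest on the next theorem. An element $q\in k^\times=K_1(k)$ defines a morphism $q:\one[1]\to\one$.

\begin{theorem}\label{thm:kummer}
For every $q\in k^\times$ there is a smooth proper dg category $\cZ$ such that $\fib(q)$ is a direct summand of $U(\cZ)$ in $\NMix_L(k;\bbQ)$.
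\end{theorem}

For $q=1$ the summand is $\one[1]\oplus\one[-1]$. Thus $\cZ$ has negative $K$-theory, and is not geometric in the sense of Orlov \cite{Orlov2}.

Informally, $\cZ$ is the Fukaya category of a closed surface of large genus, with coefficients in a local system of dg categories. It is glued from two punctured surfaces along a neck, as in the $\bbZ/2$-graded work of Lee \cite{Lee} and of Pascaleff and Sibilla \cite{PS}. The Euler class of the surface obstructs a $\bbZ$-grading. We cancel it against the central extension through which $\mathrm{Sp}_4(\bbZ)$ acts on the derived category of an abelian surface, an extension which goes back to Mukai \cite{Mukai}, Orlov and Polishchuk. The proofs are algebraic and do not use this picture.

\begin{remark}
We do not decide whether $HH^k_R$ is conservative on $\NMix_L(k;R)$, nor whether $\NMix_L(k;R)$ is generated by schemes. We also do not treat integral coefficients.
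\end{remark}

\section{Preliminaries}
\subsection{Dg categories}
Gradings are cohomological. Dg categories are taken up to Morita equivalence, so we assume them pretriangulated and idempotent complete. Limits, colimits and tensor products are derived, and $\uHom$ denotes a mapping complex or spectrum. A set of objects \emph{generates} if no proper thick subcategory contains it. A \emph{localization} is an idempotent completed Verdier quotient $\cA\to\cA/\cS$. For $a,b\in\cA$ we have, by \cite{Drinfeld},
\begin{equation}\label{eq:quot}
\fib\big(\uHom_\cA(a,b)\to\uHom_{\cA/\cS}(a,b)\big)\simeq\uHom_\cA(-,b)\otimes_\cS\uHom_\cA(a,-).
\end{equation}
A localization of a smooth dg category is smooth.

\subsection{Motives}
There are additive, localizing and $\bbA^1$-homotopy (localizing) motives \cite{CT,A1}. We write $U$ for the universal invariant in each case. For $\cA$ smooth and proper, $\uHom(U(\cA),U(\cB))$ is respectively $K$, $\bbK$ or $KH$ of $\cA^\op\otimes\cB$, with coefficients in $R$. In \S\S\ref{sub:G}--\ref{sec:kummer} we take $R=\bbQ$.

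\subsection{The periodic circle}\label{sub:G}
Let $y$ be a variable of degree $2$, and let $\bbG$ be the $\bbA^1$-homotopy motive of $k[y^{\pm1}]$. For $z\in\{y,y^{-1}\}$, the kernel of the localization $\perf k[z]\to\perf k[y^{\pm1}]$ is generated by $\cone(z)$. The endomorphism algebra of this object is $k[\epsilon]$, with $\epsilon^2=0$ and $|\epsilon|=1-|z|$. Rescaling the variable shows that $k[z]$ and $k[\epsilon]$ have $\bbA^1$-homotopy motive $\one$. As $\cone(z)$ has class zero, we get a triangle
$$\one\xrightarrow{0}\one\xrightarrow{\iota}\bbG\longrightarrow\one[1].$$

The isomorphism $y$ gives a path, in the $K$-theory space, from the free module to its double shift. Additivity gives a path back, already defined over $k$. Let $\{y\}:\one[1]\to\bbG$ be the resulting loop. For both choices of $z$, its boundary is $\pm[\cone(z)]$. Hence $(\iota,\{y\}):\one\oplus\one[1]\simeq\bbG$. Write $r:\bbG\to\one$ and $\partial:\bbG\to\one[1]$ for the projections. The last map of the triangle is $\pm\partial$. For $c\in k^\times_\bbQ$ put
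$$\gamma_c:=\{y\}+\iota c:\one[1]\longrightarrow\bbG.$$
For $\lambda\in k^\times$, the automorphism $y\mapsto\lambda y$ sends $\gamma_c$ to $\gamma_{c+\lambda}$, where $k^\times_\bbQ$ is written additively.

\begin{lemma}\label{lem:BL}
Let $W$ be a smooth $k$-scheme, and let $B=k[y]$, or $B=k[\epsilon]$ with $|\epsilon|=3$. Then $\bbK(W)\simeq\bbK(\perf W\otimes B)$.
\end{lemma}
\begin{proof}
By Zariski descent we may assume $W$ affine. Burklund and Levy \cite[Thm.~1.1]{BL} prove that $K(H^0A)\simeq K(A)$ for a coconnective ring $A$, if $H^0A$ is regular coherent and $A/H^0A$ has Tor amplitude in degrees $\geq1$ over it. This applies to $A=\mathcal O(W)\otimes B$. The negative $K$-groups follow by applying it to the schemes $W\times\bbG_m^j$ and using Bass's fundamental theorem.
\end{proof}

\section{Fillings and their gluing}
Let $\cC$ be a smooth proper dg category and $\cP:=\cC\otimes\perf k[y^{\pm1}]$.

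\begin{definition}
A \emph{positive filling} of $\cC$ is a functor $\pi:\cA\to\cP$ whose image generates $\cP$, where $\cA$ is smooth and generated by one object, such that for all $a,b\in\cA$:
\begin{itemize}
\item[(i)] $\Hom(a,b[j])$ is finite dimensional for all $j$, and zero for $j\ll0$;
\item[(ii)] $\Hom(a,b[j])\to\Hom(\pi a,\pi b[j])$ is bijective for $j\gg0$.
\end{itemize}
A \emph{negative filling} is defined by exchanging $j\ll0$ and $j\gg0$.
\end{definition}

\begin{lemma}\label{lem:loc}
A filling is a localization, with kernel generated by one object.
\end{lemma}
\begin{proof}
We treat the positive case. Let $G$ be a generator. For $N\gg0$, lift $y^N$ to $\theta:G\to G[2N]$. Let $G_\infty$ be the colimit of $G\to G[2N]\to\cdots$ in the category of $\cA$-modules. By (ii), $\uHom(a,G_\infty)\simeq\uHom(\pi a,\pi G)$ for all $a\in\cA$. In particular, $G_\infty$ is right orthogonal to $\cone(\theta)$. The fiber of $G\to G_\infty$ is built from $\cone(\theta)$ by colimits and shifts. So $\uHom(G,G_\infty)$ is the endomorphism complex of $G$ in $\cA/\langle\cone(\theta)\rangle$. The functor from this quotient to $\cP$ is thus fully faithful, and its image generates.
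\end{proof}

\begin{proposition}\label{prop:glue}
Let $\pi_+:\cA_+\to\cP$ be a positive filling and $\pi_-:\cA_-\to\cP$ a negative filling. Then $\cZ:=\cA_+\times_\cP\cA_-$ is smooth and proper, and localizing invariants send this square to a pullback square.
\end{proposition}
\begin{proof}
The mapping complexes of $\cZ$ are the fiber products of those of $\cA_\pm$ over those of $\cP$. By (i) and (ii), their total cohomology is finite dimensional. So $\cZ$ is proper.

The kernel of $\cZ\to\cA_+$ is $\ker\pi_-$. By \eqref{eq:quot} and Lemma \ref{lem:loc}, the functor $\cZ/\ker\pi_-\to\cA_+$ is fully faithful. For $a\in\cA_+$, the object $\pi_+(a\oplus a[1])$ has trivial class in $K_0$, so it lifts to $\cA_-$ by \cite{Thomason}. Hence $\cZ\to\cA_+$ is a localization with the same kernel as $\pi_-$, and symmetrically for $\cZ\to\cA_-$. This proves the last claim, and shows that $\cZ$ has a generator.

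Let $B,B_+,B_-,B_0$ be the endomorphism algebras of this generator and of its images in $\cA_+,\cA_-,\cP$. Then $B=B_+\times_{B_0}B_-$. For $\alpha,\beta\in\{+,-,0\}$, the bimodule $B_\alpha\otimes_BB_\beta$ is $B_\alpha$ if $\alpha=\beta$, and $B_0$ otherwise. For example, $B_+\otimes_B-$ kills $\fib(B\to B_+)\simeq\fib(B_-\to B_0)$. A $B$-bimodule $N$ is the finite limit of the bimodules $B_\alpha\otimes_BN\otimes_BB_\beta$. Therefore $\uHom_{B\otimes B^\op}(B,N)$ is the finite limit of the complexes
$$\uHom_{B_\alpha\otimes B_\beta^\op}(B_\alpha\otimes_BB_\beta,\;B_\alpha\otimes_BN\otimes_BB_\beta).$$
It commutes with direct sums in $N$ as soon as every $B_\alpha\otimes_BB_\beta$ is perfect over $B_\alpha\otimes B_\beta^\op$. For $\alpha=\beta$, this is the smoothness of $B_\alpha$. By symmetry and base change, it remains to show that $B_0$ is perfect over $B_+\otimes B_-^\op$.

Lift $y^{\pm N}$ to $\theta_\pm\in H^{\pm2N}(B_\pm)$, and put $\theta:=\theta_+\otimes\theta_-$. By (ii), $\theta$ acts locally nilpotently on the cohomology of the cone of $B_+\otimes B_-^\op\to B_0\otimes B_0^\op$, so $\theta-1$ acts invertibly there. Hence the cone $F$ of $\theta-1$ on $B_0\otimes B_0^\op$ is also its cone on $B_+\otimes B_-^\op$. In particular $F$ is perfect over $B_+\otimes B_-^\op$. Over $B_0\otimes B_0^\op$, the element $\theta=y^N\otimes y^{-N}$ is central, and it acts as the identity on the perfect module $B_0$. So $B_0$ is a summand of $\cone(\theta-1:B_0\to B_0)$, which lies in the thick subcategory generated by $F$.
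\end{proof}

\section{Fillings from surfaces}\label{sec:surf}
\subsection{A graded algebra}
Let $g\geq1$ and $n:=4g$. Let $\Gamma$ be the free group on $s_1,t_1,\dots,s_g,t_g$, and $w:=\prod_js_j^{-1}t_js_jt_j^{-1}$. Consider the involution
$$\sigma:=\prod_{j=1}^g(4j-3,\,4j-1)(4j-2,\,4j)$$
of $\{1,\dots,n\}$. Put $u_{4j-3}=u_{4j-2}:=1$, $u_{4j-1}:=s_j$ and $u_{4j}:=t_j$. On each orbit $v=\{i,\sigma i\}$, the function $u$ takes the value $1$ and one free generator, which we call $u_v$.

Let $\mathrm T$ be the algebra of upper triangular $n\times n$ matrices, $\Gamma$-graded by $\deg e_{ij}:=u_i^{-1}u_j$. Let $\Lambda\subset\mathrm T$ be spanned by the $e_{ij}$ with $i<j$ and by the idempotents $e_v:=e_{ii}+e_{\sigma i,\sigma i}$. This is a gentle algebra of a genus $g$ surface with one boundary component and one marked point; see \cite{HKK,LP}.

Let $\widetilde\cD$ be the bounded derived category of finite dimensional graded right $\Lambda$-modules. The group $\Gamma$ acts on it by $(\gamma N)_{\gamma\delta}:=N_\delta$. Put $P_v:=e_v\Lambda$, $Q_i:=e_{ii}\mathrm T$, $Q_{n+1}:=0$ and $S:=Q_1$. Note that $Se_v$ is two dimensional, in degrees $1$ and $u_v$.

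\begin{lemma}\label{lem:S}
\begin{itemize}
\item[(i)] The algebra $\Lambda$ has finite global dimension.
\item[(ii)] The space $\bigoplus_{\gamma,j}\Hom(S,\gamma S[j])$ has a basis consisting of $\id$ and a class $\epsilon:S\to wS[n-1]$.
\item[(iii)] For $N\in\widetilde\cD$, composition $\Hom(N,wS[n-1])\times\Hom(S,N)\to k\epsilon$ is a perfect pairing.
\end{itemize}
\end{lemma}
\begin{proof}
For $i\in v$, the kernel of the surjection $P_v\to Q_i$ is $e_{\sigma i,\sigma i+1}Q_{\sigma i+1}$. Put $i_1:=1$ and $i_{m+1}:=\sigma i_m+1$. This is the sequence $1,4,3,2,5,8,7,6,\dots$. It visits every index, and $\sigma i_n=n$. Writing $v_m$ for the orbit of $i_m$, we obtain a resolution
$$0\to\delta_nP_{v_n}\to\cdots\to\delta_1P_{v_1}\to S\to0,$$
whose differentials are the left multiplications by $\alpha_m:=e_{\sigma i_m,i_{m+1}}$. Here $\delta_1=1$ and $\delta_{m+1}=\delta_m\deg\alpha_m$. In the $j$th block these degrees are $s_j^{-1}t_j$, $s_j$, $1$, $t_j^{-1}$, the very last one being absent. Hence $\delta_n=wt_g$. Every $Q_i$ occurs as a syzygy, and the radical of $Q_i$ is $Q_{i+1}$ up to grading. This proves (i).

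The complex computing $\mathrm{Ext}^*(S,S)$ has $m$th term $Se_{v_m}$, with basis $e_{1,i_m}$ and $e_{1,\sigma i_m}$. The differential kills the first vector and sends the second to $e_{1,i_{m+1}}$. Only $e_{11}$, for $m=1$, and $e_{1n}$, for $m=n$, survive. Since $\deg e_{1n}=t_g$, this proves (ii).

The complex computing $\mathrm{Ext}^*(S,\Lambda)$ has $m$th term $\Lambda e_{v_m}$. Right multiplication by $\alpha_m$ has kernel spanned by the $e_{j,i_m}$ with $j<i_m$, and image spanned by the $e_{j,i_{m+1}}$ with $j<i_{m+1}$. So the only cohomology is the final cokernel $\mathrm Te_{nn}\simeq S^*$. Forgetting the grading, we get a natural isomorphism
$$\uHom(S,N)\simeq N\otimes_\Lambda S^*[1-n]\simeq\uHom(N,S)^*[1-n].$$
By the Yoneda lemma, it is given by composition followed by a linear form on $\mathrm{Ext}^{n-1}(S,S)=k\epsilon$. Taking homogeneous components gives (iii).
\end{proof}

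The $\Gamma$-graded derived endomorphism algebra of $S$ is formal. Indeed, a higher product of $j\geq3$ copies of $\epsilon$ would be a class $S\to w^jS[*]$, and there are none. Let $\widetilde\cQ$ be the category of $\Gamma$-graded dg $k[\epsilon]$-modules with finite dimensional cohomology. We have an equivariant functor
$$\tilde\rho:\widetilde\cD\longrightarrow\widetilde\cQ,\qquad N\mapsto\textstyle\bigoplus_\gamma\uHom(\gamma S,N).$$
It identifies the subcategory $\widetilde\cS$ generated by the $\gamma S$ with the perfect modules. It has two further properties.
\begin{itemize}
\item[(P1)] It induces isomorphisms on $\uHom(S,N)$ and on $\uHom(N,S)$. The first claim is the Yoneda lemma. The second is Lemma \ref{lem:S}(iii), because the coefficient of $\epsilon$ identifies $\uHom_{k[\epsilon]}(-,k[\epsilon])$ with a shift of the linear dual.
\item[(P2)] Its image generates. By Lemma \ref{lem:S}(iii), $\tilde\rho(P_v)$ has two dimensional cohomology, in degrees $w^{-1}$ and $u_v^{-1}w^{-1}$. These lie in different cosets of $\langle w\rangle$. So $\tilde\rho(P_v)$ is a sum of two shifted copies of the simple module $k$.
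\end{itemize}

\subsection{Coefficients}
Let $\cC$ be smooth and proper. Let $a_1,b_1,\dots,a_g,b_g$ be autoequivalences of $\cC$ such that
\begin{equation}\label{eq:rel}
\textstyle\prod_ja_j^{-1}b_ja_jb_j^{-1}\simeq[m],\qquad m\in\{4g-4,\,4g\}.
\end{equation}
Let $s_j$ and $t_j$ act on $\cC$ by $a_j[1]$ and $b_j[1]$. Since $\Gamma$ is free, this defines a coherent action, in which $w$ acts as $[m]$. We write $f_v[1]$ for the action of $u_v$, so that the $f_v$ are the $a_j$ and the $b_j$.

For a dg category $\mathcal X$ with a $\Gamma$-action, let $\Tw(\mathcal X):=(\mathcal X\otimes\cC)_{h\Gamma}$. It is generated by the objects $N\boxtimes c$, and
\begin{equation}\label{eq:tw}
\uHom(N\boxtimes c,N'\boxtimes c')=\textstyle\bigoplus_\gamma\uHom(N,\gamma N')\otimes\uHom(c,\gamma c').
\end{equation}
Applying $\Tw$ to $\widetilde\cS\subset\widetilde\cD\to\widetilde\cQ$, we get $\cS\subset\cD\xrightarrow{\rho}\cQ$. For $N\in\widetilde\cD$, let $i_N:=N\boxtimes-:\cC\to\cD$. By \eqref{eq:tw}, $\cD$ is proper, and $i_N$ has a right adjoint $i_N^R$ with $i_N^Ri_{N'}=\bigoplus_\gamma\uHom(N,\gamma N')\otimes\gamma$.

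By Lemma \ref{lem:S}(i), the minimal graded bimodule resolution of $\Lambda$ is finite. After applying $\Tw$, it shows that
\begin{equation}\label{eq:id}
\id_\cD\text{ is a finite extension of shifts of functors }i_{P_v}\circ\gamma\circ i_{P_{v'}}^R.
\end{equation}
Since $\cC$ is smooth, these functors are given by perfect bimodules. So $\cD$ is smooth.

The category $\widetilde\cQ$ is induced from the subgroup $\langle w\rangle$. It is generated by the $\gamma k$, and the graded Ext algebra of $k$ is free on a class $z:k\to w^{-1}k[2-n]$. The group $\langle w\rangle$ acts on $\cC=\cC\otimes\perf k$ through shifts of the second factor. Therefore
$$\cQ\simeq\cC\otimes\perf k[z],\qquad|z|=2-n+m=\pm2,$$
and $\rho(\cS)$ is generated by $\cC\otimes\cone(z)$. Put $z=y^{\pm1}$ according to its degree, and $\cA:=\cD/\cS$. Then $\rho$ induces a functor $\pi:\cA\to\cP$.

\begin{proposition}\label{prop:fill}
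The functor $\pi$ is a positive filling if $m=4g-4$, and a negative filling if $m=4g$.
\end{proposition}
\begin{proof}
The category $\cA$ is a localization of the smooth proper category $\cD$, and the image of $\pi$ generates by (P2). By (P1), \eqref{eq:tw} and \eqref{eq:quot}, for $a,b\in\cD$ there is a triangle
$$\uHom_\cD(a,b)\to\uHom_\cA(a,b)\oplus\uHom_\cQ(\rho a,\rho b)\to\uHom_\cP(\pi a,\pi b).$$
The first term has finite dimensional total cohomology. The cohomology of $\uHom_\cQ$ is a finitely generated $k[z]$-module, and that of $\uHom_\cP$ is its localization at $z$. Suppose $|z|=-2$. This module then vanishes in high degrees and equals its localization in low degrees, which gives (i) and (ii). The case $|z|=2$ is symmetric.
\end{proof}

\subsection{The motive of a filling}
In this subsection we use $\bbA^1$-homotopy motives. Let $M:=U(\cC)$. We denote a functor and the morphism it induces by the same letter.

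\begin{proposition}\label{prop:retract}
Let $x:\one\to M$ and $\xi:M\to\one$ satisfy $\xi x=1$, $f_vx=x$, $\xi f_v=\xi$, and
\begin{equation}\label{eq:coinv}
1-x\xi\in\Big(\sum_v(1-f_v)\End(M)\Big)\cap\Big(\sum_v\End(M)(1-f_v)\Big).
\end{equation}
Then there exist $c\in k^\times_\bbQ$ and a commutative diagram, with $\zeta\eta=1$:
\begin{equation}\label{eq:retract}
\vcenter{\xymatrix{
\one[1]\ar[r]^-{\eta}\ar[d]_{\gamma_c}&U(\cA)\ar[r]^-{\zeta}\ar[d]^{\pi}&\one[1]\ar[d]^{\gamma_c}\\
\bbG\ar[r]_-{x\otimes1}&M\otimes\bbG\ar[r]_-{\xi\otimes1}&\bbG.}}
\end{equation}
\end{proposition}
\begin{proof}
By \S\ref{sub:G}, $U(\cS)\simeq M$ via $i_S$, and $U(\cQ)\simeq M$ via $k\boxtimes-$. The inverse of the second isomorphism is given by forgetting the action of $\epsilon$, so $\rho$ corresponds to $i_S^R$. Up to signs, we get a morphism of triangles
$$\xymatrix{
M\ar[r]^-{i_S}\ar@{=}[d]&U(\cD)\ar[r]\ar[d]^{i_S^R}&U(\cA)\ar[r]\ar[d]^\pi&M[1]\ar@{=}[d]\\
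M\ar[r]_-0&M\ar[r]_-{1\otimes\iota}&M\otimes\bbG\ar[r]_-{1\otimes\partial}&M[1].}$$
We have $i_{P_v}^Ri_S=\id\oplus u_v^{-1}$ and, by Lemma \ref{lem:S}(iii), $i_S^Ri_{P_v}=(w\oplus wu_v)[1-n]$. On $M$, these act as $1-f_v^{-1}$ and $f_v-1$. By \eqref{eq:id} and additivity, it follows that $i_Sx=0$ and $\xi i_S^R=0$. By \eqref{eq:coinv}, the endomorphism $1-x\xi$ is both of the form $i_S^R\circ(-)$ and of the form $(-)\circ i_S$.

Since $i_Sx=0$, we can lift $x[1]$ to $\eta:\one[1]\to U(\cA)$. Then $\pi\eta=x\otimes\{y\}+(1\otimes\iota)o$ for some $o:\one[1]\to M$. The morphism $(1-x\xi)o$ lifts to $U(\cD)$. Subtracting this lift from $\eta$, we may assume that $o=xc$ with $c:=\xi o$. The left square now commutes.

Put $\zeta:=(\xi\otimes\partial)\pi$, so that $\zeta\eta=1$. Since $\xi i_S^R=0$, we have $(\xi\otimes r)\pi=o'(1\otimes\partial)\pi$ for some $o':M[1]\to\one$. The morphism $(1-x\xi)[1]$ kills $(1\otimes\partial)\pi$, because $i_S[1]$ does. Hence $(\xi\otimes r)\pi=c'\zeta$ with $c':=o'\circ x[1]$. Composing with $\eta$ gives $c'=c$. Thus $(\xi\otimes1)\pi=\iota c\zeta+\{y\}\zeta=\gamma_c\zeta$.
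\end{proof}

\section{The shift as a product of commutators}
Over a suitable finite extension $k_0$ of the prime field, there is an elliptic curve $E$ with an automorphism $J$ such that $J^2=-1$. One may take the curve of $j$-invariant $1728$. Let $X:=E\times E$, on which $J$ acts diagonally. Let $\mathcal L:=\mathcal O_E(0)$ be the line bundle of the origin, and $\mathcal F$ the Fourier transform of $(E,\mathcal L)$.

Let $\Gamma_0$ be the group of isomorphism classes of autoequivalences of $\perf X$ generated by:
\begin{itemize}
\item the functors $[1]$, $J^*$ and $\mathcal F\boxtimes\id$, and the pullbacks along $\mathrm{GL}_2(\bbZ)$;
\item the twists by finitely many $J$-invariant line bundles, which include $p_1^*\mathcal L$ and span $\mathrm{NS}(X)^J_\bbQ$.
\end{itemize}
This group is finitely generated. The element $J^*$ is central in it, because the Poincar\'e bundle is $J$-invariant. By uniqueness of Fourier--Mukai kernels \cite{Orlov1}, relations between triangulated equivalences also hold between the dg functors.

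\begin{lemma}\label{lem:comm}
The functor $[2]$ is a product of commutators in $\Gamma_0$.
\end{lemma}
\begin{proof}
Let $s,\varphi,\ell$ be the classes of $[1]$, $\mathcal F\boxtimes\id$ and $-\otimes p_1^*\mathcal L$ in the abelianization. Mukai's relations \cite[Thm.~3.13]{Mukai} give $\mathcal F^4\simeq[-2]$ and $(\mathcal L\otimes\mathcal F)^3\simeq[-1]$, after enlarging $k_0$ if necessary. So $4\varphi=-2s$ and $3\ell+3\varphi=-s$, whence $2s=12\ell$. By the theorem of the cube,
$$(p_1+p_2)^*\mathcal L\otimes(p_1-p_2)^*\mathcal L\simeq p_1^*\mathcal L^2\otimes p_2^*\mathcal L^2.$$
The four pullbacks of $\mathcal L$ are conjugate under $\mathrm{GL}_2(\bbZ)$. Hence $2\ell=4\ell$, and so $2s=0$.
\end{proof}

\begin{lemma}\label{lem:V}
The $J$-invariant summand of $U(\perf X)$ is $V\otimes\one$, where $V:=K_0(X)^J_\bbQ$ is finite dimensional. The invariants and the coinvariants of $\Gamma_0$ on $V\otimes V$ are one dimensional, and the canonical map between them is bijective.
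\end{lemma}
\begin{proof}
Write the Chow motive of $E$ as $\one\oplus h\oplus\mathbb L$. On $h$ we have $J^2=-1$, so $h$ has no invariants. The summand of $h\otimes h$ fixed by the transposition is $\mathbb L$; see \cite{Kunnemann}. On $(h\otimes h)^{J\otimes J}$, the automorphism $J\otimes1$ equals $-1\otimes J$, so it exchanges the two eigenspaces of the transposition. Hence the $J$-invariant part of the Chow motive of $X$ is a sum of powers of $\mathbb L$. The first claim follows by applying the $\otimes$-functor of \cite{CvsNC}, which sends $\mathbb L$ to $\one$.

Since $V\otimes\one$ is a direct summand, the Euler form is non-degenerate on $V$. So $V$ is the $J$-invariant part $\bbQ\oplus\mathrm{NS}(X)_\bbQ^J\oplus\bbQ$ of the numerical Grothendieck group. The vectors fixed by all the line bundle twists in $\Gamma_0$ are the multiples of the class of a point. An element of $\End_{\Gamma_0}(V)$ therefore acts on this class by a scalar. Since $\mathcal F\boxtimes\mathcal F\in\Gamma_0$, it acts by the same scalar on $[\mathcal O_X]$. It then does so on the twists of $[\mathcal O_X]$, which span $V$. Thus $\End_{\Gamma_0}(V)=\bbQ$. The Euler form identifies $V\otimes V$ with the self-dual representation $\End(V)$. The invariants are spanned by the identity, the coinvariants are detected by the trace, and $\dim V\neq0$.
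\end{proof}

\begin{proposition}\label{prop:C}
There exist $g\geq1$, autoequivalences $a_1,b_1,\dots,a_g,b_g$ of $\cC:=\perf X^{2g}$ satisfying \eqref{eq:rel} with $m=4g$, and morphisms $x,\xi$ as in Proposition \ref{prop:retract}.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:comm}, write $[2]=\prod_{j=1}^{g_0}\bar a_j^{-1}\bar b_j\bar a_j\bar b_j^{-1}$ in $\Gamma_0$. Choose $g_1$ generators of $\Gamma_0$, and put $g:=g_0+g_1+2$. We view $X^{2g}$ as $(X\times X)^g$. For $j\leq g_0$, put $a_j:=\bar a_j^{\boxtimes2g}$ and $b_j:=\bar b_j^{\boxtimes2g}$. For $j>g_0$, put $b_j:=\id$, and let $a_j$ run through:
\begin{itemize}
\item the generators of $\Gamma_0$, acting diagonally on the first factor $X\times X$;
\item the functor $J^*$, acting on the first copy of $X$;
\item the cyclic permutation of the $g$ factors $X\times X$.
\end{itemize}
The product of the commutators is $[2]^{\boxtimes2g}=[4g]$.

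By Lemma \ref{lem:V}, there are an invariant vector $x_0$ and an invariant linear form $\xi_0$ on $V\otimes V$, with $\xi_0(x_0)=1$. The morphisms $x:=x_0^{\otimes g}$ and $\xi:=\xi_0^{\otimes g}$ are fixed by the group $H$ generated by the $a_j$ and $b_j$.

This group contains $J^*$ acting on any copy of $X$, and $\Gamma_0$ acting diagonally on any factor $X\times X$. Take the coinvariants of $\End(M)$ under postcomposition, first for the former and then for the latter. We get $\Hom(M,\one)\otimes V^{\otimes2g}$, and then $\Hom(M,\one)$, the quotient map being composition with $\xi$. Since $\xi(1-x\xi)=0$, the element $1-x\xi$ vanishes in the $H$-coinvariants. That is, it lies in $\sum_v(1-f_v)\End(M)$. The same argument with precomposition gives the other half of \eqref{eq:coinv}.
\end{proof}

\section{Proof of Theorem \ref{thm:kummer}}\label{sec:kummer}
\subsection*{The two fillings}
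We begin over $k_0$. Propositions \ref{prop:C}, \ref{prop:fill} and \ref{prop:retract} give a negative filling $\cA_-$ of $\cC=\perf X^{2g}$, and a diagram \eqref{eq:retract} with some constant $c_-$.

Now apply \S\ref{sec:surf} to $\perf k_0$ in genus one, with $a_1=b_1=\id$, $m=0$ and $x=\xi=1$. This gives a positive filling of $\perf k_0$, with some constant $c_+$. Tensoring it with $\cC$, and its diagram with $x$ and $\xi$, gives a positive filling $\cA_+$ of $\cC$. It has a diagram \eqref{eq:retract} with constant $c_+$ and with the same bottom row as that of $\cA_-$. We write $\cD_\pm,\cS_\pm,\cQ_\pm$ for the auxiliary categories, tensored with $\cC$ in the positive case.

After enlarging $k_0$, we may assume that $c_--c_+$ is the class of some $\mu\in k_0^\times$. Extend scalars to a finite separable extension $l$ of $k$ containing $k_0$. Compose $\pi_+$ with the automorphism $y\mapsto\mu qy$ of $\cP$. By \S\ref{sub:G}, we now have $c_+-c_-=q$. By Proposition \ref{prop:glue}, $\cZ:=\cA_+\times_\cP\cA_-$ is smooth and proper over $l$.

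\subsection*{The summand}
In $\bbA^1$-homotopy motives, the two diagrams \eqref{eq:retract} exhibit
$$(\gamma_{c_+},-\gamma_{c_-}):\one[1]\oplus\one[1]\longrightarrow\bbG$$
as a retract of $(\pi_+,-\pi_-):U(\cA_+)\oplus U(\cA_-)\to M\otimes\bbG$. The fiber of the first morphism is $\fib(c_+-c_-)=\fib(q)$, and that of the second is $U(\cZ)$. Complete the squares to morphisms of triangles. We get morphisms
\begin{equation}\label{eq:split}
\fib(q)\longrightarrow U(\cZ)\longrightarrow\fib(q),
\end{equation}
whose composite is invertible by the five lemma.

\subsection*{Passage to localizing motives}
Let $W$ be an affine space and $\bbK_W(-):=\bbK(-\otimes\perf W)$. We have
$$\bbK_W(\cA_+)\simeq\cone\big(\bbK_W(\cS_+)\to\bbK_W(\cD_+)\big).$$
The fiber of $\bbK_W(\cZ)\to\bbK_W(\cA_+)$ is
$$\fib\big(\bbK_W(\cA_-)\to\bbK_W(\cP)\big)\simeq\fib\big(\bbK_W(\cD_-)\to\bbK_W(\cQ_-)\big).$$
By \eqref{eq:id}, $\bbK_W(\cD_\pm)$ is naturally a summand of a finite sum of copies of $\bbK_W(\cC)$. Moreover $\cS_+=\cC\otimes k[\epsilon]$ with $|\epsilon|=3$, and $\cQ_-=\cC\otimes k[y]$. By Lemma \ref{lem:BL}, these four terms do not depend on $W$. Hence $\bbK(\cZ)\simeq KH(\cZ)$. The same argument applies to $\cZ^\op$.

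So the morphisms between $U(\cZ)$ and the thick subcategory generated by $\one$, in either direction, are the same in localizing and in $\bbA^1$-homotopy motives. So are the morphisms inside this subcategory. Therefore \eqref{eq:split} lifts to $\NMix_L(l;\bbQ)$.

Finally, $\cZ$ is also smooth and proper over $k$. Restricting scalars, we see that its motive over $k$ has the summand $\fib(q)\otimes U(l)$. With rational coefficients, $\one$ is a summand of $U(l)$. This concludes the proof. \qed

\section{Proof of Theorem \ref{thm:def}}
For NC Chow motives $P$ and $P'$, the functor $L$ identifies $\uHom(P,P')$ with the connective cover of $\uHom(LP,LP')$. In particular, $\NChow(k)_R$ is a full idempotent complete subcategory of $\NMix_L(k;R)$. By Theorem \ref{thm:kummer} with $q=1$, it contains objects $T$ and $T^{-1}$ which are sent to $\one[1]$ and $\one[-1]$. By fullness, they are $\otimes$-inverse.

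Put $O:=T[-1]$, so that $L(O)\simeq\one$. For a NC Chow motive $P$, write $\bbK^P:=\uHom(LP,\one)$. For all $j\in\bbZ$, the functor $L$ gives an identification with a Postnikov cover:
\begin{equation}\label{eq:cover}
\uHom(P,O^{\otimes j})=\uHom(P,T^{\otimes j})[-j]\simeq(\bbK^P)_{\geq-j}.
\end{equation}
Taking $P=\one$ and $j=1$, we find a unique morphism $\one\to O$ which $L$ sends to the identity. Let $\tau:O^{-1}\to\one$ be its twist by $O^{-1}$. Under \eqref{eq:cover}, $\tau$ induces the canonical maps between the covers. Hence
\begin{equation}\label{eq:cone}
\uHom(P,C\tau\otimes O^{\otimes j})\simeq\pi_{-j}(\bbK^P)[-j].
\end{equation}
In particular $\Hom(\one,C\tau)=R$, so $C\tau\neq0$.

Extend $L$ and $t$ to ind-completions. All the categories involved are generated by compact dualizable objects in the image of $\NChow(k)_R$. So the right adjoints $L_*$ and $t_*$ are conservative, preserve colimits, and satisfy the projection formula. By the Barr--Beck theorem, $L$ and $t$ are the extensions of scalars to the commutative algebras $L_*\one$ and $t_*\one$.

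(i) Let $\one[\tau^{-1}]$ be the colimit of $\one\to O\to O^{\otimes2}\to\cdots$. The isomorphism $L(\one[\tau^{-1}])\simeq\one$ is adjoint to a morphism $\one[\tau^{-1}]\to L_*\one$. By \eqref{eq:cover}, this is an isomorphism on $\uHom(P,-)$ for every $P$, hence an isomorphism. It follows that the counit $LL_*\to\id$ is invertible on the generators $LP$, and therefore everywhere. So $L$ is the smashing localization $-\otimes\one[\tau^{-1}]$. The fiber of $\one\to\one[\tau^{-1}]$ is built from the objects $C\tau\otimes O^{\otimes j}$. Hence the kernel of $L$ is generated by the compact objects $C\tau\otimes P$. The statement on compact objects follows from the Neeman--Thomason localization theorem \cite{Neeman}.

(ii) The complexes $t(O^{-1})$ and $t(\one)$ are concentrated in different degrees, so $t(\tau)=0$. The unit $\one\to t_*\one$ therefore extends to a morphism $C\tau\to t_*\one$. By \eqref{eq:cone}, the functor $\uHom(P,-)$ sends both objects to $\pi_0\uHom(P,\one)$, compatibly with the morphisms from $\one$. So $C\tau\simeq t_*\one$. \qed

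\section{Proof of Theorems \ref{thm:hopf} and \ref{thm:exotic}}
\subsection*{Proof of Theorem \ref{thm:hopf}}
Hochschild homology is a localizing invariant, so $HH^k_R=\omega\circ L$ for a symmetric monoidal functor $\omega$ on $\NMix_L(k;R)^\oplus$. Both functors satisfy the conditions of Ayoub's formalism; see \cite{Hopf}. The morphism of Hopf dg algebras induced by $L$ is
$$\omega LL_*\omega_*(R)\longrightarrow\omega\omega_*(R).$$
It is given by the counit of $L$, which is invertible by Theorem \ref{thm:def}(i). This proves (i). For (ii), the object $C\tau\in\NMix(k;R)$ is non-zero, while $HH^k_R(C\tau)=\omega(0)=0$. \qed

\subsection*{Proof of Theorem \ref{thm:exotic}}
We have $\Phi=C\tau\otimes O$. By \eqref{eq:cone}, the only possibly non-zero homotopy group of $\uHom(U(\perf X),\Phi)$ is $K_{-1}(X)_R$, which vanishes because $X$ is regular. This proves (i).

Suppose that $T^{\otimes a}[b]\simeq\one$. Applying $t$ gives $b=0$. Applying $L$ then gives $\one[a]\simeq\one$. Since $k$ has no negative $K$-theory, $a=0$. \qed

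\section{Proof of Theorem \ref{thm:spc}}
Let $\mathcal T\subset\NMix_L(k;\bbQ)$ be the thick subcategory generated by $\one$. It is the category of perfect modules over the commutative ring spectrum $K(k)_\bbQ$. Let $\mathcal K$ be the category of NC Chow motives which $L$ sends to $\mathcal T$. It is a rigid $\otimes$-category, and a full subcategory of $\mathcal T$. Let $\mathcal N\subset\NMix(k;\bbQ)$ be the thick subcategory generated by $\mathcal K$. It is rigid, and $t$ sends it to $K^b(\mathcal K)$.

Let $q\in k^\times$. By Theorem \ref{thm:kummer}, after tensoring with $T$, the cone of $q:\one[1]\to\one$ in $\mathcal T$ comes from an object $K_q\in\mathcal K$. The triangle of this cone gives a complex
\begin{equation}\label{eq:Wq}
\one\longrightarrow K_q\longrightarrow T^{\otimes2}
\end{equation}
in $\mathcal K$. Taking two successive cones in $\mathcal N$, we obtain an object $W_q\in\mathcal N$ whose weight complex is \eqref{eq:Wq}.

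Let $I\subset k^\times_\bbQ$ be a subspace, and let $A_I$ be the trivial square-zero extension $\bbQ\oplus(k^\times_\bbQ/I)[1]$. The $1$-truncation of $K(k)_\bbQ$ is $\bbQ\oplus k^\times_\bbQ[1]$. Extension of scalars therefore gives a $\otimes$-functor $\mathcal K\to H^0(\perf A_I)$. The target is rigid, has $\End(\one)=\bbQ$, and admits a $\otimes$-functor to finite dimensional super vector spaces, given by the augmentation. By \cite{AK}, the idempotent completion $\mathcal V_I$ of its quotient by the negligible morphisms is abelian semisimple. In $\mathcal V_I$, the unit is a summand of $N\otimes N^\vee$ for every $N\neq0$. So a tensor product of non-zero objects of $K^b(\mathcal V_I)$ is non-zero. Hence the kernel $\mathfrak p_I$ of
$$\mathcal N\xrightarrow{\;t\;}K^b(\mathcal K)\longrightarrow K^b(\mathcal V_I)$$
is a prime thick $\otimes$-ideal.

If $q\in I$, then \eqref{eq:Wq} becomes split exact over $A_I$, so $W_q\in\mathfrak p_I$. If $q\notin I$, then $\one\to K_q$ has no retraction over $A_I$, so it is negligible. The image of \eqref{eq:Wq} in $K^b(\mathcal V_I)$ then has cohomology $\one$ in its first term, so $W_q\notin\mathfrak p_I$. Thus $\mathfrak p_I$ determines $I$.

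Balmer proved that a tensor triangulated functor with rigid source, which detects $\otimes$-nilpotence of morphisms, induces a surjection on spectra \cite[Thm.~1.3]{Balmer}. This applies to the full inclusion $\mathcal N\subset\NMix(k;\bbQ)$. Choosing a prime of $\NMix(k;\bbQ)$ above each $\mathfrak p_I$ gives the required injection.

If $k$ is not algebraic over a finite field, it contains $\bbQ$ or a rational function field. Then $k^\times_\bbQ$ is infinite dimensional, and has uncountably many subspaces. \qed

\begin{thebibliography}{99}
\bibitem{AK} Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"idales}. Rend. Sem. Mat. Univ. Padova \textbf{108} (2002); erratum, \textbf{113} (2005).
\bibitem{Aoki} K.~Aoki, \emph{The weight complex functor is symmetric monoidal}. Adv. Math. \textbf{368} (2020).
\bibitem{Ayoub} J.~Ayoub, \emph{L'alg\`ebre de Hopf et les groupes de Galois motiviques d'un corps de caract\'eristique nulle, I}. J. Reine Angew. Math. \textbf{693} (2014).
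\bibitem{Balmer} P.~Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}. Bull. Lond. Math. Soc. \textbf{50} (2018).
\bibitem{Bondarko} M.~Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes}. J. K-Theory \textbf{6} (2010).
\bibitem{BT} M.~Bondarko and G.~Tabuada, \emph{Picard groups, weight structures, and (noncommutative) mixed motives}. Doc. Math. \textbf{22} (2017).
\bibitem{BL} R.~Burklund and I.~Levy, \emph{On the $K$-theory of regular coconnective algebras}. Selecta Math. \textbf{29} (2023).
\bibitem{CT} D.-C.~Cisinski and G.~Tabuada, \emph{Symmetric monoidal structure on non-commutative motives}. J. K-Theory \textbf{9} (2012).
\bibitem{Drinfeld} V.~Drinfeld, \emph{DG quotients of DG categories}. J. Algebra \textbf{272} (2004).
\bibitem{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}. Publ. Math. IH\'ES \textbf{126} (2017).
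\bibitem{Kunnemann} K.~K\"unnemann, \emph{On the Chow motive of an abelian scheme}. Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1 (1994).
\bibitem{Lee} H.~Lee, \emph{Homological mirror symmetry for open Riemann surfaces from pair-of-pants decompositions}. Preprint (2016).
\bibitem{LP} Y.~Lekili and A.~Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}. Math. Ann. \textbf{376} (2020).
\bibitem{Mukai} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}. Nagoya Math. J. \textbf{81} (1981).
\bibitem{Neeman} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}. Ann. Sci. \'ENS \textbf{25} (1992).
\bibitem{Orlov1} D.~Orlov, \emph{Equivalences of derived categories and K3 surfaces}. J. Math. Sci. \textbf{84} (1997).
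\bibitem{Orlov2} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}. Adv. Math. \textbf{302} (2016).
\bibitem{PS} J.~Pascaleff and N.~Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants decompositions}. Preprint (2021).
\bibitem{Pst} P.~Pstr\k{a}gowski, \emph{Synthetic spectra and the cellular motivic category}. Invent. Math. \textbf{232} (2023).
\bibitem{Hopf} G.~Tabuada, \emph{Noncommutative mixed (Artin) motives and their motivic Hopf dg algebras}. arXiv:1412.2294.
\bibitem{A1} G.~Tabuada, \emph{$\mathbf A^1$-homotopy theory of noncommutative motives}. J. Noncommut. Geom. \textbf{9} (2015).
\bibitem{CvsNC} G.~Tabuada, \emph{Chow motives versus noncommutative motives}. J. Noncommut. Geom. \textbf{7} (2013).
\bibitem{Weight} G.~Tabuada, \emph{Weight structure on noncommutative motives}. arXiv:1111.6892.
\bibitem{Thomason} R.~Thomason, \emph{The classification of triangulated subcategories}. Compositio Math. \textbf{105} (1997).
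\end{thebibliography}
\end{document}
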